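# Fully Dynamic Constant-Stretch Spanners against an Adaptive Adversary with Polylogarithmic Worst-Case Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A subgraph $H$ of a graph $G$ is an *$\alpha$-spanner* if no distance in $H$ exceeds $\alpha$ times the corresponding distance in $G$. For a graph subject to edge insertions and deletions, we maintain an $O(k\log k)$-spanner with $O(n^{1+1/k})$ edges in polylogarithmic worst-case update time. The algorithm succeeds with high probability against an *adaptive* adversary, even one that sees its entire state. The parameter $k$ may be as large as $\Theta(\sqrt{\log n/\log\log n})$, and the exponent in the update time does not depend on $k$.

The stretch is within a factor $O(\log k)$ of the best possible for this size. Against an adaptive adversary, earlier algorithms with constant stretch needed polynomial update time. Polylogarithmic update time was known only in the amortized sense and with polylogarithmic stretch.

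## 1 Introduction

Every graph on $n$ nodes has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges [ADD+93]. Dense graphs of high girth show that this size forces stretch $\Omega(k)$. The dynamic spanner problem asks how quickly such a subgraph can be repaired after an edge is inserted or deleted.

Baswana, Khurana and Sarkar [BKS12] achieved essentially the optimal tradeoff in polylogarithmic amortized time. Bodwin and Krinninger [BK16] asked for guarantees on every single update and gave the first sublinear ones: $\tilde O(n^{3/4})$ for stretch 3 and $\tilde O(n^{5/9})$ for stretch 5. Bernstein, Forster and Henzinger [BFH19] then obtained worst-case time $O(1)^k\log^3 n$ for stretch $2k-1$.

All of these algorithms assume an *oblivious* adversary, whose updates do not depend on the spanner. The assumption fails as soon as the output influences the input, for instance when a user deletes the edges of a path found in the spanner. Beimel et al. [BKM+22, Open Question 4.8] ask whether a $(2k-1)$-spanner of size $\tilde O(n^{1+1/k})$ can be maintained in polylogarithmic time against an *adaptive* adversary. The bounds for that model are as follows.

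| Reference | Stretch | Size | Update time |
|---|---|---|---|
| [BBG+22] | $\mathrm{polylog}\,n$ | $\tilde O(n)$ | $\mathrm{polylog}\,n$, amortized |
| [BBG+22] | $n^{o(1)}$ | $\tilde O(n)$ | $n^{o(1)}$, worst case |
| [BSS22] | $3$ | $O(n^{3/2})$ | $\tilde O(\sqrt n)$, worst case |
| [BSS22] | $2k-1$ | $\tilde O(n^{1+1/k})$ | $\mathrm{poly}(n)$, worst case |
| [CP25] | $\mathrm{poly}(k)\,2^{O(1/\xi^6)}$ | $n^{1+O(1/k)}$ | $n^{O(\xi)}$, worst case |
| This paper | $O(k\log k)$ | $O(n^{1+1/k})$ | $\mathrm{polylog}\,n$, worst case |

The algorithm of Chuzhoy and Parter [CP25] is deterministic and applies for $512\le k\le(\log n)^{1/49}$ and $1/k\le\xi\le1/400$.

### 1.1 Our results

We answer the question of Beimel et al. up to a factor $O(\log k)$ in the stretch, with a worst-case time bound.

**Theorem 1.1.** *There is an absolute constant $c_0>0$ such that for every $2\le k\le c_0\sqrt{\log n/\log\log n}$ there is a fully dynamic algorithm that, starting from the empty graph, maintains an $O(k\log k)$-spanner with $O(n^{1+1/k})$ edges in worst-case update time $(\log n)^{O(1)}$. At each update these guarantees hold with high probability against an adversary that sees all past random choices of the algorithm.*

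The spanner is stored explicitly, so each update changes only polylogarithmically many of its edges. At the two ends of the range of $k$, we get polylogarithmic worst-case update time for:

- constant stretch with $O(n^{1+\xi})$ edges, for every fixed $\xi>0$;
- stretch $O(\sqrt{\log n\log\log n})$ with $n^{1+o(1)}$ edges.

Edge weights in $[1,R]$ are handled by running one instance for each power of two. This doubles the stretch and multiplies the size by $O(1+\log R)$.

We do not obtain stretch exactly $2k-1$, size $\tilde O(n)$, or a deterministic algorithm.

### 1.2 Technical contributions

Let $q=n^{\Theta(1/k)}$. We can afford $q^{O(1)}$ spanner edges and $q^{O(1)}$ preprocessing time per *node*, but only polylogarithmic time per *edge*.

We first cut the graph into pieces in which a random walk of length $t=O(k\log k)$ typically spreads over a $1/q$ fraction of the piece. It is natural to sample $q^{O(1)}$ edges at each node, and to replace a sample once a noticeable fraction of it has been deleted. The difficulty is that the walks from two nearby nodes may overlap in only a $q^{-O(1)}$ fraction of their mass. An adversary can destroy such a small overlap without triggering any replacement.

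Our main idea is to *steer* the walks so that their overlap becomes large. If the walk from $v$ is conditioned to head for $y$, and the walk from $y$ to head for $v$, then the two have the same distribution at the halfway point. We cannot store a sample for every destination. However, steering towards a distant node is approximately a mixture of steerings towards $q^{O(1)}$ random *landmarks*, so one sample per node, landmark and step is enough. The walks stop $t$ steps before they would reach the landmark. Their load is therefore spread evenly over the edges, and the landmarks are no weak spot.

Two further ideas make this work dynamically. First, we prepare many replacement samples in advance and prove that *every* combination of them behaves like the true walk (Lemma 4.2). It then does not matter that the adversary influences which ones are in use. Second, each deletion sends polylogarithmically many tokens backwards along the walks. The tokens determine both which samples to use and which edges can no longer be guaranteed a short path. Those edges are simply reinserted.

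### 1.3 Other related work

Decomposing a graph, sampling within the pieces and pruning after deletions is the approach of [BBG+22]. Decompositions with overlapping pieces are central to [CP25]. Our decomposition is inspired by Tomon's $\alpha$-maximal graphs [Tom24] and by the connection between slowly spreading walks and small non-expanding sets [ABS10]. Haeupler and Paramonov [HP26] keep the congestion of random walks low against an adaptive adversary by resampling.

We borrow several standard devices. Keeping one edge from each node to each cluster comes from [BS07], and spanning part of the edges while passing on the rest appears in [BK16]. Steering is a Doob transform, our tokens follow the rotor-router rule [PDDK96], and the approximation step in Lemma 4.2 is Maurey's empirical method. Section 6 is the logarithmic method [BS80] with rebuilding in the background.

## 2 Preliminaries

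Graphs are undirected and unweighted. Auxiliary graphs may have parallel edges and have at most $4n^2$ edges. We assume that $n$ is sufficiently large. The notation $\tilde O$ hides factors $(\log n)^{O(1)}$, and *whp* means with probability $1-n^{-C}$ for any desired constant $C$. Polylogarithmically many bits of precision suffice for all arithmetic and sampling.

Fix an integer $3\le k\le\sqrt{\log n/\log\log n}$ and put
$$q=\lceil n^{2/k}\rceil,\quad t=\lceil k\ln k\rceil,\quad L=2t,\quad \varepsilon=10^{-5},\quad \delta=\varepsilon/L^2,\quad \eta=\varepsilon\delta/L^3 .$$
The numbers $L$, $1/\delta$ and $1/\eta$ are $\tilde O(1)$. The number $q$ is at least $(\log n)^k$ and exceeds every fixed power of $\log n$. We will obtain stretch $4L+1$ and size $nq^{O(1)}$, with an absolute constant in the exponent, and rescale $k$ at the end.

To bound the stretch of a subgraph, it suffices to consider pairs of nodes that are adjacent in the graph. This motivates the following intermediate goal.

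**Definition 2.1.** A *partial spanner* for a graph undergoing deletions consists of a set $A$ of undeleted edges and a shrinking set of undeleted edges called *guarded*. The endpoints of every guarded edge must be at distance at most $4L+1$ in $A$. An edge that stops being guarded without being deleted is *released*, and must be reported.

**Lemma 2.2 (Update extension [ADK+16], [BK16, Lemma 2.5]).** *A fully dynamic spanner algorithm for $4n^2$ updates yields one for arbitrarily many updates. The stretch is unchanged, and the size and worst-case update time grow by constant factors.*

The reduction deterministically distributes the edges between two periodically restarted instances, so it also applies to adaptive adversaries.

Besides the usual Chernoff and Hoeffding bounds, we need the following one.

**Lemma 2.3 (Adaptive concentration).** *Let $X_1,X_2,\ldots\in[0,2]$ be adapted to a filtration, and let $\mu_i$ be the expectation of $X_i$ given the past. With probability at least $1-e^{-x}$, we have $\sum_{i\le j}X_i\ge\frac12\sum_{i\le j}\mu_i-2x$ for all $j$.*

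*Proof.* By convexity, the conditional expectation of $e^{-X_i/2}$ is at most $1-(1-1/e)\mu_i/2\le e^{-\mu_i/4}$. Hence $\exp\sum_{i\le j}(\mu_i/4-X_i/2)$ is a nonnegative supermartingale starting at 1. It ever exceeds $e^x$ with probability at most $e^{-x}$. ∎

## 3 Decomposition into Spread Pieces

A *piece* is obtained from a subgraph by splitting nodes into copies, distributing the edges of each node among its copies, and adding dummy loops. An edge gives two directed *darts* and a dummy loop gives one. We require that each of the $N\le n^2$ nodes of the piece has exactly $d$ outgoing darts. The transition matrix $P$ of the random walk on the piece is then symmetric. A path in a piece maps to a walk in the original graph that is no longer.

For $0\le a\le L$ define
$$\rho_a=\max\{N^{(1-1/k)^a},\,q\},\qquad \gamma_a=N^{-\min\{a/t,\,1\}} .$$
For $a\le t$, convexity gives $(1-1/k)^a\le1-a/t+1/k$. Since $N^{1/t}\le N^{1/k}\le q$, we get
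$$\rho_a\le qN\gamma_a,\qquad \gamma_a\gamma_{a'}\le\gamma_{a+a'},\qquad \gamma_{a-1}\le q\gamma_a,\qquad \gamma_t=\gamma_L=1/N. \tag{1}$$

A piece is *spread* if a random walk $w_0,w_1,\ldots$ from a uniformly random node satisfies
$$\Pr[\,N P^a(w_0,w_a)>\rho_a\,]\le a\eta\qquad\text{for all }0\le a\le L. \tag{2}$$
This always holds for $a=0$, and more generally whenever $\rho_a\ge N$.

**Lemma 3.1.** *In time $\tilde O(m)$, the edges of a graph with $m$ edges and at most $n$ nodes can whp be partitioned into a set $E_0$ of size $nq^{O(1)}$ and the edge sets of spread pieces. The pieces have $nq^{O(1)}$ nodes in total. Each has $d\ge q^{20}$ and at most $\eta Nd/2000$ dummy loops.*

### 3.1 Algorithm

The algorithm is recursive. A call receives a subgraph and repeats the following round, in which $m'$ and $n'$ count its remaining edges and non-isolated nodes.

1. If $m'\le n'q^{21}$, add the remaining edges to $E_0$ and stop.
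2. Set $d=\lfloor\eta m'/(1000n')\rfloor\ge q^{20}$. Split each node $v$ into $\lceil\deg(v)/d\rceil$ copies and pad them with loops. The resulting piece has $N=O(n'/\eta)$ nodes and at most $n'd\le\eta Nd/2000$ loops.
3. For each $1\le a\le L$ with $\rho_a<N$, run the trial below $\Theta(\eta^{-1}\log n)$ times. If no trial succeeds, output the piece and stop.
4. Otherwise take one successful trial, remove its parts from the subgraph, and recurse on each part with the splitting undone.

**A trial.** Choose $p=\lceil\rho_{a-1}/8\rceil$ independent uniform nodes $z_1,\ldots,z_p$. From each, run $s=\lceil N/(4\rho_{a-1})\rceil$ independent walks of length $a-1$. Let $C_i$ be the set of nodes at which exactly one of the $ps$ walks ends, that walk being one of those run from $z_i$.

Call a pair $(i,v)$ *heavy* if at least $\theta=\eta d\rho_a/(256p)$ darts lead from $C_i$ to $v$. The trial *succeeds* if the heavy pairs account for at least $\eta Nd/256$ darts. Its $i$-th *part* consists of the edges underlying the darts of heavy pairs $(i,v)$. An edge that qualifies for two parts is placed in only one.

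### 3.2 Analysis

*Proof of Lemma 3.1.* We first show that the output pieces are spread. Suppose that a piece violates (2), and let $a$ be the least index at which it does. Then $\rho_a<N$ and $\rho_{a-1}\le N$. With probability at least $\eta$, a walk $z,\ldots,u,v$ of length $a$ from a uniform node satisfies both
$$NP^{a-1}(z,u)\le\rho_{a-1}\quad\text{and}\quad NP^a(z,v)>\rho_a .$$

In a trial for $a$, let $V_i=\{v:NP^a(z_i,v)>\rho_a\}$, so that $|V_i|\le N/\rho_a$. Let $X$ be the number of darts from $C_i$ to $V_i$, summed over $i$. Condition on one walk leading from $z_i$ to a node $u$ with $NP^{a-1}(z_i,u)\le\rho_{a-1}$. The probability that another walk ends at $u$ is at most
$$(s-1)\rho_{a-1}/N+(p-1)s/N\le\tfrac14+\tfrac1{32}+\tfrac18<\tfrac12 .$$
Hence $\mathbb E X\ge ps\eta d/2\ge\eta Nd/64$. As $X\le Nd$, we have $X\ge\eta Nd/128$ with probability at least $\eta/128$. Pairs that are not heavy contribute at most $p(N/\rho_a)\theta=\eta Nd/256$ to $X$, so in this event the trial succeeds. Thus whp the piece is not output.

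Next we bound the sizes. A successful trial removes $\Omega(\eta m')$ edges, even after discounting loops, so a call has $\tilde O(1)$ rounds. Since $ps=O(N)$, the number $n_i$ of nodes in the $i$-th part satisfies
$$n_i\le s+sd/\theta=O\big(n'/(\eta^2\rho_a)\big)\le n'/\sqrt q .$$
The recursion therefore has depth at most $k$.

Put $\beta=1/(k-1)$. Then $p\le\rho_{a-1}\le\rho_a^{1+\beta}$, and so $\sum_i n_i^{1+\beta}=\tilde O(n'^{\,1+\beta})$. Consequently, the sum of the $(1+\beta)$-th powers of the node counts grows by a factor $\tilde O(1)$ per level of recursion. All calls together have at most $(\log n)^{O(k)}n^{1+\beta}=nq^{O(1)}$ nodes. This gives both size bounds.

Finally, a round takes time $\tilde O(m')$, and calls on the same level are edge-disjoint. ∎

## 4 Maintaining Steered Random Walks

Fix a piece from Lemma 3.1. In this section we maintain a sparse subgraph in which each node reaches most endpoints of its steered walks, together with counters that bound the exceptions. The symbols $\mathbb E_v,\mathbb E_w,\mathbb E_y$ denote averages over the nodes of the piece.

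### 4.1 Landmarks and steering

We begin by damping the large entries of $P^a$. For $1\le a\le L$, let
$$s_a=\lceil\eta N/\rho_a\rceil,\qquad Q_a(v,w)=P^a(v,w)\,(1-P^a(v,w))^{s_a-1}.$$
The matrix $Q_a$ is symmetric and $Q_a\le P^a$. Moreover, $s_aQ_a(v,w)$ is the probability that exactly one of $s_a$ independent walks of length $a$ from $v$ ends at $w$. An entry of $P^a$ that is at most $\rho_a/N$ loses at most an $\eta$ fraction of its value. By (1) and (2),
$$Q_a(v,w)\le\frac1{s_a}\le\frac{q\gamma_a}{\eta},\qquad \sum_{v,w}(P^a-Q_a)(v,w)\le2L\eta N. \tag{3}$$

Choose a list $Z$ of $r=q^5$ independent uniform nodes, the *landmarks*. Repeated entries are treated as distinct landmarks, and $\mathbb E_z,\mathbb E_c$ denote averages over $Z$. A *state* is a triple $\sigma=(w,z,j)$ consisting of a node, a landmark and a *layer* $0\le j\le L$.

**Lemma 4.1 (Estimation).** *In time $\tilde O(Nq^8)$ we can whp compute the following.*

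1. *Numbers $\varphi(w,z)\ge0$ with $NQ_t(w,z)-\eta\le\varphi(w,z)\le NQ_t(w,z)$, for all nodes $w$ and landmarks $z$.*
2. *A weight $h(\sigma)\in[1,2q/\eta]$ for every state, such that $h(w,z,L)=1+\varphi(w,z)$ and, for $j<L$, the weight $h(w,z,j)$ is within a factor $e^{\delta/L}$ of $\sum_{w'}P(w,w')h(w',z,j+1)$.*
3. *For every state $\sigma=(w,z,j)$ and every $1\le a\le L-j$, an estimate with additive error at most $\delta$ of*
$$\Delta_a(\sigma)=1-\frac{e^{-\delta}}{h(\sigma)}\sum_{w'}Q_a(w,w')\,h(w',z,j+a).$$

The proof is by direct sampling and appears in Appendix A.

Put $M(v,w)=\mathbb E_z\,\varphi(v,z)\varphi(w,z)$. Whp, for all $v,w,z$,
$$\mathbb E_w\varphi(w,z)\le1,\qquad \mathbb E_z\varphi(w,z)\le2,\qquad \mathbb E_z\mathbb E_w\varphi(w,z)\ge\tfrac12,\qquad M(v,w)\le NP^L(v,w)+\varepsilon. \tag{4}$$
The first inequality follows from $\varphi\le NP^t$. For the others, replace $\varphi$ by $NQ_t$, whose entries are at most $q/\eta$. Over the choice of $Z$, the three expectations are then at most $1$, at least $1-2L\eta$, and at most $NP^{2t}(v,w)$, respectively. Hoeffding's inequality gives (4). It follows from Lemma 4.1(2) that
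$$\mathbb E_z h(w,z,j)\le3e^\delta\le4\qquad\text{for all }w,j. \tag{5}$$

The *steered walk* moves from $(w,z,j)$ to $(w',z,j+1)$ with probability proportional to $P(w,w')h(w',z,j+1)$. Let $K$ be its transition matrix. For $\sigma=(w,z,j)$ and $\sigma'=(w',z,j+a)$, multiplying along paths gives
$$e^{-\delta}P^a(w,w')\frac{h(\sigma')}{h(\sigma)}\ \le\ K^a(\sigma,\sigma')\ \le\ e^{\delta}P^a(w,w')\frac{h(\sigma')}{h(\sigma)}. \tag{6}$$
For such pairs define $\tilde K_a(\sigma,\sigma')=e^{-\delta}Q_a(w,w')h(\sigma')/h(\sigma)$, and let $\tilde K_0$ be the identity. Then
$$\tilde K_a(\sigma,\sigma')\le\min\{K^a(\sigma,\sigma'),\,q^3\gamma_a\}, \tag{7}$$
and $\Delta_a(\sigma)$ is exactly the mass lost in row $\sigma$ when $K^a$ is replaced by $\tilde K_a$. A set in the second argument of a matrix denotes summation over that set.

Declare a state *defective* if one of its estimates in Lemma 4.1(3) exceeds $4\delta$. Every other state has $\Delta_a(\sigma)\le5\delta$ for all $a$. A defective state has $\Delta_a(\sigma)>3\delta$ for some $a$, whereas (6) gives
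$$h(\sigma)\Delta_a(\sigma)\le2\delta h(\sigma)+\sum_{w'}(P^a-Q_a)(w,w')\,h(w',z,j+a).$$
So for this $a$, the last sum is at least $\delta h(\sigma)$. Summing over $w,z,j,a$ and using (3) and (5), we obtain
$$\sum_{\sigma\text{ defective}}h(\sigma)\le\delta^{-1}L^2\cdot2L\eta N\cdot4r=8\varepsilon Nr. \tag{8}$$

### 4.2 Samples that the adversary may choose

For every dart $(w,w')$, landmark $z$ and layer $j<L$, independently create a Poisson number of *arcs* from $(w,z,j)$ to $(w',z,j+1)$, with mean $h(w',z,j+1)/r$.

By (5), the means for one dart and one layer sum to at most 4. We first draw the total number of these arcs, and then draw their landmarks using prefix sums stored at $(w',j+1)$. This takes time $\tilde O(Nd)$ overall, and whp each dart carries $\tilde O(1)$ arcs.

Order the arcs leaving each state randomly, cut them into *blocks* of $b=q^{12}$ arcs, and discard the incomplete block. Conditioned on the out-degrees, the heads of all arcs are independent, and those of arcs leaving $\sigma$ have distribution $K(\sigma,\cdot)$. Put $D=d/r\ge q^{15}$. By Poisson concentration, whp
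$$\mathrm{indeg}(\sigma)\le e^\delta Dh(\sigma),\qquad e^{-\delta}Dh(\sigma)\le\mathrm{outdeg}(\sigma)\le2Dh(\sigma), \tag{9}$$
where the out-degree bounds apply to layers $j<L$.

A *selection* picks one block at each state outside layer $L$. Its *walk* repeatedly follows a uniformly random arc of the selected block. The next lemma holds for all selections at once, which is why the adversary gains nothing by influencing the selection.

**Lemma 4.2.** *Whp the following holds for every selection, every state $\sigma_0=(v,z,0)$ and every set $T$ of states in layer $L$ with landmark $z$. The probability that the selection's walk from $\sigma_0$ avoids defective states and ends in $T$ is at most $K^L(\sigma_0,T)+9\varepsilon$.*

*Proof.* Fix $z$ and consider only states with this landmark, so that each layer has $N$ states. Condition on the out-degrees.

**Step 1: a small family of test functions.** Fix $j<L$ and put $u=N\gamma_{L-j}\ge1$. Call a function on layer $j+1$ *admissible* if it has the form
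$$f=\sum_{i=j+1}^{L}\tilde K_{i-j-1}(\cdot,B_i),$$
where $B_i$ is a set of at most $N\gamma_{L-i}$ states in layer $i$.

Consider one summand, and let $a=i-j-1$. Form $B_i'$ by keeping each element of $B_i$ with probability $p_a=\min\{1,q^4\gamma_a\}$. If $p_a<1$, then by (7) each value of $\tilde K_a(\cdot,B_i')/p_a$ is a sum of independent variables in $[0,1/q]$ with total mean at most 1. By the Chernoff and Markov inequalities, some choice of $B_i'$ approximates the summand within $\delta$ at every state and has
$$|B_i'|\le2q^4\gamma_aN\gamma_{L-i}\le2q^4N\gamma_{L-j-1}\le2q^5u .$$
Here we used (1). If $p_a=1$, then $B_i'=B_i$ has the same properties.

Hence there is a family $\mathcal F$ of at most $(N+1)^{2Lq^5u}\le e^{q^6u}$ functions with values in $[0,2L]$ that approximates every admissible function within $L\delta$. This family does not depend on the arcs.

**Step 2: few states have a biased block.** Fix $g\in\mathcal F$ and a state $\sigma$ in layer $j$. By Hoeffding's inequality, the probability that the average of $g$ over the heads of some block of $\sigma$ exceeds $(Kg)(\sigma)+\delta$ is at most
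$$n^{O(1)}e^{-\delta^2b/(2L^2)}\le e^{-q^{11}}/N .$$
These events are independent for different states. More than $u/q^4$ of them therefore occur with probability at most $e^{-q^7u}$.

Call $\sigma$ *biased for $f$* if the average of $f$ over some block of $\sigma$ exceeds $(Kf)(\sigma)+3L\delta$. A union bound over $\mathcal F$, $j$ and $z$ shows that whp every admissible $f$ has at most $N\gamma_{L-j}/q^4$ biased states in layer $j$. We assume this from now on.

**Step 3: backward induction.** Set $B_L=T$. Going down the layers, define
$$f_j=\sum_{i=j}^L\tilde K_{i-j}(\cdot,B_i),$$
where for $j<L$ the set $B_j$ consists of the states in layer $j$ that are biased for $f_{j+1}$. Inductively, $f_{j+1}$ is admissible and $|B_j|\le N\gamma_{L-j}/q^4$.

For $\sigma$ in layer $j$, let $\Psi(\sigma)$ be the probability that the selection's walk from $\sigma$ avoids defective states and ends in $T$. We claim that
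$$\Psi(\sigma)\le f_j(\sigma)+8L\delta(L-j).$$
This is clear if $j=L$ or if $\sigma$ is defective. It also holds if $\sigma\in B_j$, because then $f_j(\sigma)\ge1$. For any other state, the average of $f_{j+1}$ over the selected block is at most
$$(Kf_{j+1})(\sigma)+3L\delta\ \le\ \sum_{i>j}K^{i-j}(\sigma,B_i)+3L\delta\ \le\ f_j(\sigma)+8L\delta,$$
since $\Delta_a(\sigma)\le5\delta$ for all $a$. The claim follows by induction.

Finally, (7) and (1) give
$$f_0(\sigma_0)\le K^L(\sigma_0,T)+\sum_{i<L}q^3\gamma_i\cdot\frac{N\gamma_{L-i}}{q^4}\le K^L(\sigma_0,T)+\frac Lq .$$
Since $8L^2\delta+L/q\le9\varepsilon$, the lemma follows. ∎

### 4.3 Algorithm

Put $W=\lceil L/\varepsilon\rceil$. Each arc has a counter, initially zero. Let $\tau(\sigma)$ be the sum of the counters on the arcs leaving $\sigma$.

**Tokens.** To *kill* an arc, we place $W$ tokens on it, one after another. A token on an arc increments the counter of that arc and visits its tail $\sigma$. If $\sigma=(v,z,0)$, the token stops and we record an *arrival* at $(v,z)$. Otherwise the token continues on an arc entering $\sigma$, and these arcs take turns in a fixed cyclic order. If there is no such arc, the token disappears.

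When an edge is deleted, we kill all arcs carried by its two darts.

**Blocks.** Each state outside layer $L$ has an *active* block, initially arbitrary, whose arcs are marked. The token visits to the state are grouped into rounds of $b$ visits.

1. At the start of a round, choose a block with the smallest sum of counters.
2. At each visit, mark one more arc of the chosen block and unmark one arc of the block that was active in the previous round, if any.
3. At the end of the round, make the chosen block active.

Marks are counted with multiplicity. The subgraph $A_1$ consists of the undeleted edges that carry a marked arc.

**Initialization.** We kill all arcs leaving defective states. We also record $\lceil8\varepsilon WDh(v,z,0)\rceil$ extra arrivals at each pair $(v,z)$, without changing any counter. Let $\ell(v,z)$ denote the total number of arrivals at $(v,z)$ so far.

### 4.4 Analysis

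Let $U_v$ be the set of nodes at distance more than $L$ from $v$ in $A_1$.

**Lemma 4.3.** *Whp, initialization takes time $\tilde O(Nd)$ and records at most $50\varepsilon WNd$ arrivals, and the following holds for every sequence of deletions. Each deletion takes time $\tilde O(1)$ and causes $\tilde O(1)$ arrivals. After initialization and after each deletion, $|A_1|\le Nq^{18}$ and*
$$\varepsilon+\sum_{w\in U_v}P^L(v,w)\,\varphi(w,z)\ \le\ \frac{4\,\ell(v,z)}{WD}\qquad\text{for all }v,z. \tag{10}$$

*Proof.* A deletion creates $\tilde O(1)$ tokens. Each makes at most $L$ steps, and a step takes time $\tilde O(1)$ if the blocks of each state are kept in a priority queue. Each state has at most $3b$ marked arcs, so $|A_1|\le3bNrL\le Nq^{18}$.

By (8) and (9), initialization creates at most $16\varepsilon WNd$ tokens. By (5), there are at most $32\varepsilon WNd+Nr$ extra arrivals. This proves all claims except (10).

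Let $\psi(\sigma)$ be the probability that the walk along active blocks from $\sigma$ uses a killed arc. We show by backward induction that, in layer $j$,
$$\psi(\sigma)\le\frac{e^{2\delta(L-j)}}{W}\left(\frac{\tau(\sigma)}{Dh(\sigma)}+3(L-j)\right). \tag{11}$$
Both sides vanish for $j=L$. For $j<L$, consider an arc from $\sigma$ to $\sigma'$ with counter $x$. Conditioned on taking this arc, the walk uses a killed arc with probability at most
$$\frac{e^{2\delta(L-j-1)}}{W}\Big(e^\delta(x+1)+3(L-j-1)\Big).$$
Indeed, if the arc itself is killed, then $x\ge W$ and the expression is at least 1. Otherwise the cyclic order and (9) give $\tau(\sigma')\le(x+1)e^\delta Dh(\sigma')$, and the induction hypothesis applies.

The active block had the smallest sum of counters at most $2b$ visits ago. By (9), the average of $x$ over this block is therefore at most $e^\delta\tau(\sigma)/(Dh(\sigma))+2$. Averaging proves (11).

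For $\sigma_0=(v,z,0)$, inequality (11) gives $\psi(\sigma_0)\le2\tau(\sigma_0)/(WDh(\sigma_0))+6\varepsilon$. A walk that uses no killed arc avoids defective states. It also follows only edges of $A_1$ and dummy loops, so it ends at a node outside $U_v$. Applying Lemma 4.2 with $T=\{(w,z,L):w\notin U_v\}$, we find
$$\sum_{w\in U_v}K^L\big(\sigma_0,(w,z,L)\big)\le\frac{2\tau(\sigma_0)}{WDh(\sigma_0)}+15\varepsilon .$$
By (6), the sum in (10) is at most $4\tau(\sigma_0)/(WD)+30\varepsilon h(\sigma_0)$. Now (10) follows from $h(\sigma_0)\ge1$ and $\ell(v,z)\ge\tau(\sigma_0)+8\varepsilon WDh(\sigma_0)$. ∎

## 5 Maintaining a Partial Spanner

We now use the arrivals to decide which edges to release.

**Lemma 5.1.** *For a piece from Lemma 3.1, there is a partial spanner with $Nq^{O(1)}$ edges, preprocessing time $\tilde O(Nd)$ and worst-case deletion time $\tilde O(1)$. Initially it guards at least a $1/400$ fraction of the edges. These guarantees hold whp against an adaptive adversary.*

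Each landmark $c$ will label a cluster. Define
$$\Lambda(c,y)=\mathbb E_w\,\varphi(w,c)M(w,y),\qquad \lambda_c=\mathbb E_y\Lambda(c,y),$$
$$\Gamma(v,y)=\mathbb E_w\,M(v,w)M(w,y)=\mathbb E_c\,\varphi(v,c)\Lambda(c,y).$$
The symmetric function $\Gamma$ measures how much the walks from $v$ and $y$ overlap. By (4) and two applications of Jensen's inequality,
$$\lambda_c\le2,\qquad \mathbb E_v\mathbb E_c\,\varphi(v,c)\lambda_c=\mathbb E_v\mathbb E_y\Gamma(v,y)\ge\big(\mathbb E_z\mathbb E_w\varphi(w,z)\big)^4\ge\tfrac1{16}. \tag{12}$$

If $\Gamma(v,y)>0$, then
$$\pi_{v,y}(c)=\frac{\varphi(v,c)\Lambda(c,y)}{r\,\Gamma(v,y)}$$
is a probability distribution on the landmarks. Otherwise put $\pi_{v,y}=0$. We precompute the $r^2$ numbers $\mathbb E_w\varphi(w,c)\varphi(w,z)$, and from them all values of $\Lambda$ and $\lambda$, in time $\tilde O(Nr^2)$. We can then sample from any $\pi_{v,y}$ in time $\tilde O(r)$.

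### 5.1 Algorithm

**Bins.** For each node $v$ and landmark $c$, fill a *bin* $(v,c)$ with
$$\max\big\{0,\ \lfloor D\varphi(v,c)\lambda_c/16-q^{12}\rfloor\big\}$$
darts leaving $v$, using each dart at most once. This is possible because these numbers sum to at most $d/4$ for each $v$. Discard dummy loops from the bins, and remove the darts of an edge when it is deleted. An edge is guarded as long as one of its darts lies in a bin.

For each node $u$ and landmark $c$, keep a list of all darts $(v,u)$ that lie in a bin with label $c$. The subgraph $A_2$ contains the edge of the first dart in each nonempty list. We maintain $A=A_1\cup A_2$.

**Charges.** Group the arrivals, including the initial ones, into consecutive *batches* of size $Wq^{11}$. Whenever a batch is complete, do the following with fresh randomness.

1. Choose one of its arrivals uniformly, say at $(u,z)$.
2. Choose node $y$ with probability $\varphi(y,z)/N$. With the remaining probability, or if $\Gamma(u,y)=0$, stop.
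3. Draw $c$ from $\pi_{u,y}$ and $c'$ from $\pi_{y,u}$, and *charge* the bins $(u,c)$ and $(y,c')$. A charge removes $q^{11}$ darts from the bin, or empties it if fewer remain.

This takes time $\tilde O(q^{11})$, which we spread over the arrivals of the next batch. Each arrival thus costs $\tilde O(1)$ time in the worst case.

### 5.2 Analysis

Call two nodes *far* if their distance in $A_1$ exceeds $2L$. The next lemma says that nodes with a large overlap can become far only after many arrivals.

**Lemma 5.2.** *If $v$ and $y$ are far, then*
$$\Gamma(v,y)\le\frac4{WD}\,\mathbb E_z\big[\ell(v,z)\varphi(y,z)+\ell(y,z)\varphi(v,z)\big].$$

*Proof.* Every node lies in $U_v\cup U_y$. By (4) and (10), the nodes of $U_v$ contribute to $\Gamma(v,y)$ at most
$$\sum_{w\in U_v}\Big(P^L(v,w)+\frac\varepsilon N\Big)\,\mathbb E_z\varphi(w,z)\varphi(y,z)\ \le\ \frac4{WD}\,\mathbb E_z\,\ell(v,z)\varphi(y,z).$$
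The contribution of $U_y$ is bounded symmetrically. ∎

Say that $v$ is *attached* to $c$ if
$$\mathbb E_y\big[\Lambda(c,y)\cdot\mathbf 1\{v,y\text{ are far}\}\big]<\lambda_c/2 .$$
If two nodes are attached to the same landmark, then some $y$ is far from neither. Their distance in $A_1$ is therefore at most $4L$.

**Lemma 5.3.** *Whp, after initialization and after every deletion, $v$ is attached to $c$ whenever bin $(v,c)$ is nonempty.*

*Proof.* Fix a bin $(v,c)$. Define the *value* of an arrival as the expected number of charges to this bin if that arrival is chosen in step 1. Suppose that $v$ is currently not attached to $c$. By Lemma 5.2, the total value of the arrivals so far is
$$\begin{aligned}
\sum_y\pi_{v,y}(c)\sum_z\frac{\ell(v,z)\varphi(y,z)+\ell(y,z)\varphi(v,z)}{N}
&\ge\frac{rWD}4\,\mathbb E_y\big[\pi_{v,y}(c)\,\Gamma(v,y)\cdot\mathbf 1\{v,y\text{ are far}\}\big]\\
&\ge\frac{WD\,\varphi(v,c)\lambda_c}8 .
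\end{aligned}$$

Let $X_i\in[0,2]$ be the number of charges that batch $i$ makes to the bin. Given the entire history up to the completion of the batch, the expectation of $X_i$ is the total value of the batch divided by $Wq^{11}$. This is true for any adaptive adversary, since the random choices are made afterwards.

All batches except the last two have been fully processed. The conditional expectations for the fully processed batches therefore sum to at least $D\varphi(v,c)\lambda_c/(8q^{11})-4$. Lemma 2.3 holds whp for all bins and all times simultaneously. It shows that the completed charges suffice to remove
$$D\varphi(v,c)\lambda_c/16-O(q^{11}\log n)$$
darts. If the bin was ever nonempty, this exceeds its initial size. So the bin is now empty. ∎

*Proof of Lemma 5.1.* Consider a guarded edge, with its dart $(v,u)$ in bin $(v,c)$. Then $A_2$ contains an edge $\{v',u\}$ whose dart lies in bin $(v',c)$. By Lemma 5.3, both $v$ and $v'$ are attached to $c$. Hence the distance from $u$ to $v$ in $A$ is at most $4L+1$.

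The time and size bounds follow from Lemma 4.3 and $|A_2|\le Nr$. By (12), the bins receive at least $Nd/256-Nr(q^{12}+1)$ darts. At most $\eta Nd/2000$ of them are loops, and the initial arrivals remove at most $100\varepsilon Nd=Nd/1000$. At least $Nd/400$ darts remain, so at least $Nd/800$ edges are guarded. The piece has at most $Nd/2$ edges. ∎

**Corollary 5.4.** *Every graph with $m$ edges and at most $n$ nodes has a partial spanner with $nq^{O(1)}$ edges that initially guards all edges. Preprocessing takes time $\tilde O(m)$. Each deletion takes worst-case time $\tilde O(1)$ and thus releases $\tilde O(1)$ edges. These guarantees hold whp against an adaptive adversary.*

*Proof.* Apply Lemma 3.1. Put the edges of $E_0$ into $A$, where they guard themselves, and apply Lemma 5.1 to each piece. At most $399m/400$ edges remain unguarded. Repeat the construction on these edges until none remain, and take the union of the results. There are $O(\log n)$ repetitions, so each deletion is passed to $O(\log n)$ structures. ∎

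## 6 From Partial Spanners to Worst-Case Update Time

It remains to handle inserted and released edges, which we treat alike.

*Proof of Theorem 1.1.* By Lemma 2.2, it suffices to handle $4n^2$ updates. Regard every insertion as creating a new edge. An edge receives a *stamp* when it is inserted, and whenever some partial spanner releases it while it is present in $G$.

**Algorithm.** Consider a dyadic interval of steps $I=(T-2^j,T]$, where $j\ge1$ and $2^j$ divides $T$. We run an instance $\mathcal D_I$ of Corollary 5.4 on the edges stamped during $I$, according to the following schedule.

1. During $(T,\,T+2^{j-1}]$, perform the preprocessing, divided evenly among the steps.
2. During $(T+2^{j-1},\,T+2^j]$, go through the updates made since the start of $I$ at a rate of four per step. Pass the deletions of its edges to $\mathcal D_I$.
3. From time $T+2^j$ to time $T+3\cdot2^j$, the instance is *live*. It has caught up and receives deletions as they occur.
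4. During the next $2^j$ steps, dismantle the instance.

The spanner $H$ consists of the edges of $G$ that were stamped in the last four steps or belong to the set $A$ of some instance. We maintain it by reference counts.

**Time and size.** At any moment there are $O(1)$ instances for each $j$, and each processes at most four deletions per step. Hence each step produces $\tilde O(1)$ stamps. A stamp is not a deletion, so it causes no further releases.

An instance for an interval of length $2^j$ therefore has $\tilde O(2^j)$ edges. Building and dismantling it take time $\tilde O(1)$ per step. Summing over the $O(\log n)$ instances gives worst-case update time $\tilde O(1)$ and $|H|\le nq^{O(1)}$.

**Stretch.** Let $e$ be an edge of $G$, last stamped at step $T_0$. If $T_0$ is among the last four steps, then $e\in H$. Otherwise the instance for the interval of length 2 containing $T_0$ has already become live. The instance of a parent interval becomes live no later than the end of the live period of either child. So some instance $\mathcal D_I$ with $T_0\in I$ is live now.

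This instance initially guarded $e$. It has not released $e$, since that would have produced a later stamp. Its set $A$ thus joins the endpoints of $e$ by a path of length at most $4L+1$. The instance has received all deletions, so this path lies in $H$.

The input of each instance is fixed before it makes any random choice, and Corollary 5.4 permits adaptive deletions. A union bound over the instances shows that all guarantees hold whp.

We have obtained stretch $4L+1=O(k\log k)$ and size $n^{1+C/k}$ for an absolute constant $C\ge2$. Running the algorithm with $\lceil Ck\rceil$ in place of $k$ proves the theorem. ∎

## A Proof of Lemma 4.1

An *$a$-experiment from $x$* runs $s_a\le N$ independent walks of length $a$ from $x$ and reports the nodes at which exactly one walk ends. It takes time $\tilde O(s_a)$ and reports node $w$ with probability $s_aQ_a(x,w)$.

**Part 1.** Run $q^3$ independent $t$-experiments from each landmark $z$. Multiply the frequency with which $w$ is reported by $N/s_t$, which is at most $q/\eta$. By Hoeffding's inequality, the result is whp within $\eta/2$ of $NQ_t(w,z)$. Subtract $\eta/2$ and take the positive part to obtain $\varphi(w,z)$.

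**Part 2.** Process the layers from $L-1$ down to $0$. Let $h(w,z,j)$ be the average of $h(w',z,j+1)$ over $q^3$ independent uniform darts $(w,w')$ leaving $w$. All weights stay in $[1,2q/\eta]$. By Hoeffding's inequality, each average is whp within $\delta/L$ of its conditional expectation. Both numbers are at least 1, so they differ by a factor of at most $e^{\delta/L}$.

**Part 3.** Fix $z$, $j$ and $a$, and put $J=q^3\lceil N/s_a\rceil$. Repeat the following $J$ times. Choose a uniform node $x$, run an $a$-experiment from $x$, and give each reported node $w$ the credit
$$\frac{N}{s_aJ}\cdot\frac{e^{-\delta}\,h(x,z,j+a)}{h(w,z,j)}\ \le\ \frac1q .$$
By the symmetry of $Q_a$, the total credit of $w$ has expectation $1-\Delta_a(w,z,j)$. This is at most 1 by (7), which uses only Part 2. The total is a sum of independent variables in $[0,1/q]$, so it deviates from its mean by more than $\delta$ with probability at most $2e^{-\delta^2q/3}$.

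Each part takes time $\tilde O(Nq^3)$ per landmark, and hence $\tilde O(Nq^8)$ in total. ∎
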